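\documentclass{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\ua}{\underline{a}}
\newcommand{\oa}{\overline{a}}

\begin{document}

\title[Global synchronization for singular SPDEs]{Negative Lyapunov Exponents and Global Synchronization for Singular SPDEs}
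\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60H17, 60L30, 37H15, 37H20, 37L55, 60G22.}
\keywords{singular SPDEs, random dynamical systems, Lyapunov exponents, synchronization by noise, fractional noise}

\begin{abstract}
We determine the long-time behaviour of scalar singular SPDEs $(\partial_t-\Delta)u=f(u)+\Sigma(u)\xi$ on the torus, throughout the subcritical regime. The drift is dissipative at infinity. The noise is stationary and Gaussian, it may be fractional in time, and only its spatial mean has to be nondegenerate. If $\Sigma$ has no zero, there is exactly one stationary point, its top Lyapunov exponent is strictly negative, and it attracts every bounded set almost surely at this exponential rate. No smallness, convexity or Markov property is needed. If $\Sigma$ has zeros, we give a criterion for synchronization that is sharp up to one critical case. The method also shows that the Lyapunov exponents of the Chafee--Infante equation with additive noise are always negative, which answers a question of Blumenthal, Engel and Neam\c{t}u.
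\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper describes the global dynamics of the scalar equation
\begin{align}\label{MAIN}
\begin{cases}
(\partial_t-\Delta)u=f(u)+\Sigma(u)\xi,& t>0,\\
u(0,\cdot)=u_0\in C(\T^d).
\end{cases}
\end{align}
The drift $f$ is dissipative at infinity, $\Sigma$ is smooth and bounded, and $\xi$ is a stationary Gaussian noise of parabolic regularity $-1-\kappa$ with $\kappa\in(0,1)$. The product is renormalised in the sense of \cite{Hai14}. Examples are the damped generalised parabolic Anderson model, where $f(u)=\mu u$ with $\mu<0$, and the Allen--Cahn equation, where $f(u)=u-u^3$. The noise may be correlated in time, and then the solution is not a Markov process.

\medskip
\noindent\textbf{Motivation and main idea.}
For $f(u)=\mu u$ and $\kappa<1/3$, Ghani Varzaneh \cite{GV26} associated a random dynamical system with \eqref{MAIN} and constructed local stable, unstable and center manifolds around a given stationary point. To turn this into a description of the dynamics, one has to know the stationary points and the signs of their Lyapunov exponents. In \cite{GV26} the top exponent of the zero solution is shown to be negative if $\Sigma(0)=0$, $\mu<0$ and the noise is weak. Blessing Neam\c{t}u and Ghani Varzaneh \cite{BGV26} then obtained a random attractor for every $\mu<0$, also for temporally fractional noise. They proved that it is a single point if $\mu$ is sufficiently negative, and for every $\mu<0$ if the noise is white in time. In these results the contraction comes from the drift. They leave open the case of weak damping with fractional noise, and that of a drift with several wells, where contraction has to be produced by the noise.

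For Markovian equations there is a well-developed theory of synchronization in order-preserving systems \cite{CF98,CS04,CCLR07,FGS17,BS20,GT20}. Its input is unique ergodicity or mixing of the transition semigroup. It reaches scalar SDEs with additive fractional noise by enlarging the state space \cite[Section~4.1]{FGS17}, but we know of no such ergodic theory for \eqref{MAIN} with noise correlated in time. Rosati \cite{Ros22} treats KPZ equations with fractional forcing, using the linear structure given by the Cole--Hopf transform.

Less is known about the sign of the top exponent. For scalar It\^o equations it can be computed from the invariant density \cite{CF98}. Negativity has been proved for reaction--diffusion systems with weak additive noise \cite{GT24}, and for SDEs with strong additive fractional noise \cite{BGV25}. For the Chafee--Infante equation with additive noise, it is stated as an open problem in the introduction of \cite{BEN23}.

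We replace the Markov property by one feature of the noise: adding a smooth compactly supported function $h(t)$ to $\xi$ changes its law only by a density. If $\Sigma>0$ and $h\geq0$, this shift pushes all solutions upwards. We use it in two ways.

A strong, short push lifts a stationary solution above any given solution. Afterwards the two are driven by the same noise and remain ordered. The shifted noise is still typical, so the lifted solution has the original time averages, and the gap must close. This is a dynamical form of the finite energy arguments of percolation theory \cite{NS81}.

A weak, long push gives the sign of the exponent. Raise the noise by $\eps$ during the interval $[-T,0]$. The linearized flow $\psi$ is positive, so contributions from different times cannot cancel, and the stationary solution moves by an amount of order at least $\eps\sum_{j\leq T}\psi^{-j,0}1$. On the other hand, the shift has Cameron--Martin norm $O(\eps T^\nu)$ with $\nu<1$. As in the Cram\'er--Rao inequality, this bounds the mean displacement. Hence $\psi^{-j,0}$ is small for most $j$, and a pigeonhole argument upgrades this to exponential decay. The comparison between the response to a uniform field and its Gaussian cost is in the spirit of the Imry--Ma argument, as developed by Aizenman and Wehr \cite{AW90}.

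To carry this out for a singular equation we use the moving barriers of Esquivel and Schwarzfischer \cite{ES26}. They were introduced to prove a priori bounds. Here they also convert a shift of the noise into a shift of the initial condition.

\medskip
\noindent\textbf{Main contributions.}
Set
\begin{align}\label{barriers}
\ua:=\sup\{a:\Sigma(a)=0,\ f(a)\geq0\},\qquad
\oa:=\inf\{a:\Sigma(a)=0,\ f(a)\leq0\},
\end{align}
with $\sup\emptyset=-\infty$ and $\inf\emptyset=\infty$. These numbers depend neither on the noise nor on the renormalisation.

\begin{enumerate}
\item We classify the global dynamics of \eqref{MAIN}. The following is an informal version of Theorem~\ref{classification}.

\begin{theorem*}
Suppose that the spatial mean of the noise is nondegenerate.
\begin{itemize}
\item If $\ua<\oa$, in particular if $\Sigma$ has no zero, there is a unique stationary point. Its top Lyapunov exponent is strictly negative. It attracts all bounded sets almost surely at this exponential rate, both forwards and in the pullback sense.
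\item If $\ua>\oa$, there is no synchronization.
\item If $\ua=\oa=a$, the constant $a$ is stationary. If its top exponent is negative, it attracts all bounded sets exponentially fast. If this exponent is positive, there are two exponentially stable stationary points, one on each side of $a$.
\end{itemize}
\end{theorem*}

In the first case, unstable and center manifolds therefore never occur, and the stable set is the whole phase space.

\item For the equation of \cite{GV26,BGV26} with $\Sigma(0)\neq0$, we obtain synchronization for every $\mu<0$, every noise intensity and every Hurst index for which the equation is defined. If $\Sigma(0)=0$, we identify the threshold of a pitchfork bifurcation. See Corollary~\ref{linear}.

\item The key step is Theorem~\ref{negative}: a stationary point that does not anticipate the noise, and whose values lie in an invariant interval free of zeros of $\Sigma$, has a negative top exponent. The same idea settles the question from \cite{BEN23}; see Theorem~\ref{CI}.
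\end{enumerate}

The case where $\ua=\oa=a$ and the top exponent at $a$ vanishes is not decided here. Convergence of the renormalised models is taken as a hypothesis, and Remark~\ref{examples} lists cases in which it is known. We do not treat the sine--Gordon equation, which is also studied in \cite{BGV26}.

\medskip
\noindent\textbf{Structure of the paper.}
Section~\ref{pre} contains the assumptions and the local solution theory. Section~\ref{path} is deterministic, and its main estimate is Lemma~\ref{shift}. Section~\ref{prob} supplies the probabilistic tools. The main results are proved in Section~\ref{main}. The appendix derives the quantitative form of the local theory that we need.

\section{Preliminaries}\label{pre}

\subsection{Notations}
\begin{itemize}
\item We write $\T^d=(\R/2\pi\Z)^d$ and $X=C(\T^d)$. The supremum norm and the associated operator norm are denoted by $\|\cdot\|$. The spatial mean of $v$ is $\langle v\rangle$, and $P_t=e^{t\Delta}$.
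\item Real numbers are identified with constant functions. Inequalities in $X$, including strict ones, hold at every point. For an interval $J$, the set of $u\in X$ with values in $J$ is $X_J$. A positive operator $\Psi$ on $X$ satisfies $\|\Psi\|=\|\Psi1\|$.
\item We let $\Omega=\mathcal S'(\R\times\T^d)$ and $\theta_t\xi=\xi(\cdot+t,\cdot)$. For a random variable $F$ we write $F_t=F\circ\theta_t$. Functions $h\in C_c^\infty(\R)$ of time are regarded as spatially constant elements of $\Omega$.
\item The symbol $\poly(x,y)$ stands for $C(1+x+y)^p$ with deterministic constants $C,p$.
\item The density of a set $S\subset\mathbb N$ is $\lim_T T^{-1}\#(S\cap[1,T])$. A sequence \emph{tends to zero in density} if it does so along a set of density one.
\end{itemize}

\subsection{Ingredients}
The following two assumptions are in force throughout, except in Section~\ref{secCI}.

\begin{assumption}\label{coef}
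The function $\Sigma$ is smooth and bounded together with all its derivatives. The function $f$ is smooth and its derivatives grow at most polynomially. There are $\delta,y_0>0$ such that $f(y)/y\leq-2\delta$ for $|y|\geq y_0$.
\end{assumption}

Fix a smooth compactly supported probability density on $\R^{1+d}$ that is even in $x$. Let $\rho_n$ be its parabolic rescaling to scale $1/n$, and put $\xi_n=\rho_n*\xi$.

\begin{assumption}\label{noise}
The measure $\P$ on $\Omega$ is centred Gaussian, with
\[
\E\,\xi(g)^2=\sum_{k\in\Z^d}\int_\R|\hat g(\zeta,k)|^2S_k(\zeta)\dd\zeta ,
\]
where the spectral densities $S_k(\zeta)\geq0$ are even in $k$ and in $\zeta$. Moreover:
\begin{enumerate}
\item[(N1)] There are $c>0$, $\beta\in[0,1)$ and $\beta'\geq0$ such that $S_0(\zeta)\geq c\min\{|\zeta|^{\beta},|\zeta|^{-\beta'}\}$.
\item[(N2)] Give the noise symbol $\Xi$ the degree $-1-\kappa$, for some $\kappa\in(0,1)$. There are deterministic renormalisation constants, vanishing on trees with a polynomial factor, for which the renormalised models $\mathcal Z_n(\xi)$ of $\xi_n$ converge in probability on compact sets to a model $\mathcal Z(\xi)$. The norm of $\mathcal Z$ on each compact set has moments of all orders.
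\end{enumerate}
\end{assumption}

\begin{remark}\label{examples}
Condition (N1) holds for $S_k(\zeta)=q_k|\zeta|^{1-2H}$ with any $H\in(0,1)$, as soon as $q_0>0$. The other modes may vanish. Condition (N2) says that the equation makes sense. For $\kappa<1/3$ it is established in \cite[Section~3]{GV26} for noise that is white in time, and in \cite[Section~2.2]{BGV26} for fractional noise. For space-time white noise in $d=1$ see \cite{HP15}, and for general criteria see \cite{CH16,HS24}. The BPHZ constants of trees with a polynomial factor vanish by reflection symmetry.
\end{remark}

By \cite{BCCH21}, see also \cite[Theorem~1.1]{BB26}, the solution associated with $\mathcal Z_n(\xi)$ is the classical solution of
\begin{align}\label{classical}
(\partial_t-\Delta)u=f(u)+\Sigma(u)\xi_n-\mathcal C_n(u),
\qquad
\mathcal C_n(u)=\sum_{\mathfrak t}c_{n,\mathfrak t}\prod_{v\in\mathfrak t}\Sigma^{(k_v)}(u).
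\end{align}
The sum runs over finitely many rooted trees, and $k_v$ is the number of children of the vertex $v$. The constants $c_{n,\mathfrak t}$ do not depend on $f$ or $\Sigma$. Every tree has a leaf, so $\mathcal C_n$ vanishes at the zeros of $\Sigma$. For $\kappa<1/3$ the counterterm is a multiple $C_n\Sigma'\Sigma$.

We use the local theory in the following form, which is proved in Appendix~\ref{app}.

\begin{proposition}\label{local}
There are $\alpha,\vartheta\in(0,1)$ and $C,p\geq1$ with the following property. Consider an admissible periodic model of norm at most $K\geq1$ on $[-2,3]\times\T^d$. Let $R\geq1$ and $L=C(KR)^p$. If $0\leq s<t\leq1$ and $L(t-s)^\vartheta\leq1$, then the solution map $\varphi^{s,t}$ is defined and $C^2$ near $\{\|u\|\leq R\}$. On this ball,
\begin{align}
\|\varphi^{s,t}(u)-P_{t-s}u\|+\|D\varphi^{s,t}(u)-P_{t-s}\|&\leq L(t-s)^\vartheta,\label{short}\\
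\|\varphi^{s,t}(u)\|_{C^\alpha}+\|D\varphi^{s,t}(u)\|_{X\to C^\alpha}&\leq L(t-s)^{-1/2}.\label{smooth}
\end{align}
Both $\varphi^{s,t}(u)$ and $D\varphi^{s,t}(u)v$ are jointly continuous in the model, $u$ and $v$. The constants depend on $\Sigma$ and $f$ only through bounds on their derivatives, and $f=0$ is allowed.
\end{proposition}

Pass to a subsequence along which the models converge almost surely. Let $K(\xi)$ be $2$ plus the norm of $\mathcal Z(\xi)$ on $[-2,3]\times\T^d$. Let $\Omega_0$ be the set of $\xi$ for which $\mathcal Z_n(\xi)$ converges on all compact sets and $K_t=O(|t|^\eps)$ as $|t|\to\infty$, for every $\eps>0$. This set is invariant under all $\theta_t$, and it has full measure by the Borel--Cantelli lemma.

For $\xi\in\Omega_0$ we write $\varphi^{s,t}_{\xi,n}$ for the solution map of \eqref{classical} and $\varphi_\xi^{s,t}$ for that of the model $\mathcal Z(\xi)$. The subscript $\xi$ is dropped when the noise is not varied. In the setting of \cite{GV26}, the map $\varphi_\xi^{0,t}$ is the cocycle constructed there, evaluated at $\mathcal Z(\xi)$.

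\section{Pathwise estimates}\label{path}

In this section $\xi\in\Omega_0$ is fixed. The classical equation \eqref{classical} obeys the comparison principle, and we build barriers for it as in \cite{ES26}. If $c$ is a $C^1$ function of time, the chain rule shows that $w(r)=\varphi_n^{s,r}(u+c(r))$ satisfies
\begin{align}\label{barrier}
(\partial_r-\Delta)w=f(w)+\Sigma(w)\xi_n-\mathcal C_n(w)+\dot c(r)\,D\varphi_n^{s,r}(u+c(r))1 .
\end{align}

\subsection{Global bounds and positivity}
The first estimate below is that of \cite{ES26}, adapted to a nonlinear drift. Other a priori bounds for \eqref{MAIN} can be found in \cite{CFW26,EW26}.

\begin{lemma}\label{global}
The maps $\varphi^{s,t}$, $s\leq t$, are defined on all of $X$. They are $C^2$ and order-preserving, they form a flow, and $\varphi_\xi^{s+r,t+r}=\varphi_{\theta_r\xi}^{s,t}$. The maps $\varphi_n^{s,t}$ and their derivatives converge pointwise to $\varphi^{s,t}$ and its derivative. For $0\leq s\leq t\leq1$ and $\|u\|\leq R$,
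\begin{gather}
\|\varphi^{s,t}(u)\|\leq e^{-\delta(t-s)}\|u\|+M,\label{diss}\\
e^{-\mathsf p}\leq D\varphi^{s,t}(u)1\leq e^{\mathsf p},\qquad
\|\varphi^{0,1}(u)\|_{C^\alpha}\leq\mathsf p,\qquad
\|D\varphi^{0,1}(u)\|_{X\to C^\alpha}\leq e^{\mathsf p},\label{deriv}
\end{gather}
where $M=\poly(K)$ and $\mathsf p=\poly(K,R)$. The same bounds hold for $\varphi_n$ if $n$ is large.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We prove \eqref{diss} for $\varphi_n$. Let $\tilde\varphi_n$ be the flow of \eqref{classical} with $f=0$. For a constant $c$, the map $\tilde\varphi_n(c+\cdot)-c$ is the flow with coefficient $\Sigma(c+\cdot)$, whose bounds do not depend on $c$. By \eqref{short} there is $\tau$ with $\tau^{-1}=\poly(K)$ such that
\[
\|\tilde\varphi_n^{s,r}(c)-c\|\leq1,\qquad 0\leq D\tilde\varphi_n^{s,r}(c)1\leq2
\qquad(c\in\R,\ r-s\leq\tau).
\]
Take $c(r)=y_0+1+e^{-\delta(r-s)}\|u\|$ and $w(r)=\tilde\varphi_n^{s,r}(c(r))$. Then $w\geq c-1\geq y_0$, so
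\[
f(w)\leq-2\delta w\leq2\dot c\leq\dot c\,D\tilde\varphi^{s,r}_n(c)1 .
\]
By \eqref{barrier} for $\tilde\varphi_n$, the function $w$ is a supersolution of \eqref{classical}. Hence $\varphi_n^{s,r}(u)\leq e^{-\delta(r-s)}\|u\|+y_0+2$. The lower bound is symmetric. Iterating $\lceil1/\tau\rceil$ times gives \eqref{diss}.

\textbf{Step 2.} Apply Proposition~\ref{local} with radius $R+M$, on subintervals of a length $\tau$ with $L\tau^\vartheta\leq1/2$. Their number is $\poly(K,R)$. Continuity in the model shows, one subinterval at a time, that the limiting solution exists and that $\varphi_n$ and $D\varphi_n$ converge. Order preservation, the flow identities and \eqref{diss} pass to the limit. On each subinterval the derivative is a positive operator that maps $1$ into $[\frac12,\frac32]$. The chain rule, together with \eqref{smooth} on the last subinterval, gives \eqref{deriv}.
\end{proof}

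The proof of the first part of the next lemma is Mueller's argument \cite{Mue91}, which was used pathwise in \cite{CFG17}.

\begin{lemma}\label{positive}
Let $s<t$.
\begin{enumerate}
\item If $v\geq0$ and $v\neq0$, then $D\varphi^{s,t}(u)v>0$. Consequently, $u\leq u'$ and $u\neq u'$ imply $\varphi^{s,t}(u)<\varphi^{s,t}(u')$.
\item If $\Sigma(a)=0$, then $\varphi^{s,t}(a)-a$ has everywhere the same sign, positive, zero or negative, as $f(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the flow property we may assume $0\leq s<t\leq1$.

(1) Write $D\varphi^{s,t}(u)$ as a product of $j$ positive operators $\Psi$ over steps of length $\tau=(t-s)/j$. By \eqref{short}, $\|\Psi-P_\tau\|\leq L\tau^\vartheta$, with $L$ independent of $j$. Suppose that $v>0$ on an open ball of radius $r>\sqrt\tau$, and let $x$ lie in the concentric ball of radius $r+\sqrt\tau$. The first ball contains a closed ball of radius $\sqrt\tau$ whose centre is within $2\sqrt\tau$ of $x$. Thus $v\geq\eps\chi$ for some $\eps>0$ and some bump function $0\leq\chi\leq1$ with $P_\tau\chi(x)\geq c_d>0$. For large $j$ we get $\Psi v(x)\geq\eps(c_d-L\tau^\vartheta)>0$. After $j$ steps the radius has grown by $\sqrt{j(t-s)}$, which exceeds the diameter of $\T^d$ if $j$ is large. The consequence follows by integrating the derivative along the segment from $u$ to $u'$.

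(2) Since $\Sigma(a)=\mathcal C_n(a)=0$, we have $\partial_r\varphi_n^{r,t}(a)=-f(a)D\varphi_n^{r,t}(a)1$. Therefore
\[
\varphi_n^{s,t}(a)-a=f(a)\int_s^tD\varphi_n^{r,t}(a)1\dd r .
\]
By \eqref{deriv}, the integrand is bounded below by a positive constant, uniformly in large $n$.
\end{proof}

\begin{definition}
An interval $I=(a_1,a_2)$, possibly unbounded, is a \emph{trap} if $\Sigma$ has no zero in $I$, if $\Sigma(a_1)=0\leq f(a_1)$ whenever $a_1$ is finite, and if $\Sigma(a_2)=0\geq f(a_2)$ whenever $a_2$ is finite.
\end{definition}

By Lemma~\ref{positive}, the set $X_I$ is forward invariant for every trap $I$. If $\Sigma$ has no zero, then $\R$ is a trap.

\subsection{Shifting the noise}
Replacing $\xi$ by $\xi+h$ adds the term $\Sigma(u)h_n$ to \eqref{classical}, where $h_n=\rho_n*h$. We show that this dominates a shift of the initial condition. The lemma is stated for $\Sigma>0$. Where $\Sigma<0$, it holds with the sign of $h$ reversed.

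\begin{lemma}\label{shift}
Let $h\in C_c^\infty(\R)$, and assume that the shifted noises below belong to $\Omega_0$.
\begin{enumerate}
\item If $h$ vanishes near $[s,t]$, then $\varphi_{\xi+h}^{s,t}=\varphi_\xi^{s,t}$.
\item If $I$ is a trap on which $\Sigma>0$, and $h\geq0$, then $\varphi_{\xi+h}^{s,t}\geq\varphi_\xi^{s,t}$ on $X_I$.
\item Let $J$ be a compact interval on which $\Sigma>0$. There are $m_J>0$ and $\tau=\tau_J\in(0,1]$, the latter depending measurably on $K(\xi)$, with the following property. If $h\geq0$, $0\leq z<m_J\int_0^\tau h$ and $u,u+z\in X_J$, then
\[
\varphi_{\xi+h}^{0,\tau}(u)\geq\varphi_\xi^{0,\tau}(u+z),
\qquad
\varphi_{\xi-h}^{0,\tau}(u+z)\leq\varphi_\xi^{0,\tau}(u).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to prove the claims for $\varphi_n$ with $n$ large. Then (1) is clear. For (2), the comparison principle shows that $\varphi^{s,\cdot}_{\xi,n}(u)$ takes values in the closure of $I$, where $\Sigma\geq0$. It is therefore a subsolution of the shifted equation.

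For (3), choose $\eta\in(0,1]$ and $m_J>0$ such that $\Sigma\geq2m_J$ within distance $\eta$ of $J$. Choose $\tau$ with $L\tau^\vartheta\leq\eta$, where $L$ corresponds to $K(\xi)$ and to a radius $R$ with $J\subset[-R,R]$. For large $n$, the function
\[
c(r)=z\int_0^rh_n\Big/\int_0^\tau h_n
\]
increases from $0$ to $z$ and satisfies $\dot c\leq m_Jh_n$. Put $w(r)=\varphi^{0,r}_{\xi,n}(u+c(r))$. The heat semigroup preserves $X_J$, so \eqref{short} gives $\Sigma(w)\geq2m_J$ and $D\varphi_{\xi,n}^{0,r}(u+c(r))1\leq2$. The last term in \eqref{barrier} is thus at most $\Sigma(w)h_n$. Hence $w$ is a subsolution for the noise $\xi+h$ that starts from $u$, which gives the first inequality. In the same way, $\varphi^{0,r}_{\xi,n}(u+z-c(r))$ is a supersolution for $\xi-h$, which gives the second.
\end{proof}

Fix a nonzero $\chi\in C_c^\infty((0,1))$ with $\chi\geq0$. Let $\mathcal H$ be the countable family of functions $\pm j\chi(k\,\cdot)$ with $j,k\geq1$ integers.

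\begin{corollary}\label{overtake}
Assume that $\xi+h\in\Omega_0$ for all $h\in\mathcal H$. For every compact interval $J$ without zeros of $\Sigma$ there are $h^\pm\in\mathcal H$ such that
\[
\varphi^{0,1}_{\xi+h^-}(u)\leq\varphi_\xi^{0,1}(u')\leq\varphi^{0,1}_{\xi+h^+}(u)
\qquad\text{for all }u,u'\in X_J .
\]
\end{corollary}

\begin{proof}
Let $J=[c_1,c_2]$, and say $\Sigma>0$ on $J$. Choose $h\in\mathcal H$ nonnegative, supported in $(0,\tau_J)$, with $m_J\int h>c_2-c_1$. With $\tau=\tau_J$, Lemma~\ref{shift}(3) gives
\[
\varphi^{0,\tau}_{\xi+h}(u)\geq\varphi^{0,\tau}_{\xi+h}(c_1)\geq\varphi_\xi^{0,\tau}(c_2)\geq\varphi_\xi^{0,\tau}(u').
\]
On $[\tau,1]$ the two flows agree and preserve order. So $h^+=h$ works, and symmetrically so does $h^-=-h$.
\end{proof}

\subsection{Extremal stationary points}
Put $B=\sum_{j\geq1}e^{-\delta(j-1)}M_{-j}$. This variable has moments of all orders. On $\Omega_0$ it satisfies $B_1=e^{-\delta}B_0+M_0$ and $B_t=O(|t|^\eps)$ for every $\eps>0$. Iterating \eqref{diss} gives
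\begin{align}\label{absorb}
\|\varphi^{s,k}(u)\|\leq e^{-\delta(k-s)}\|u\|+B_k\qquad(k\in\Z,\ s\leq k).
\end{align}

\begin{lemma}\label{extremal}
The limits $Y^\pm=\lim_{n\to\infty}\varphi^{-n,0}(\pm n)$ exist in $X$. They satisfy $\|Y^\pm\|\leq B$ and $\varphi^{0,t}(Y^\pm)=Y_t^\pm$ for all $t\geq0$. If $t_j\to\infty$ and $\|u_j\|\leq e^{o(t_j)}$, then the sequence $\varphi^{-t_j,0}(u_j)$ is relatively compact, and its limit points lie between $Y^-$ and $Y^+$.
\end{lemma}

\begin{proof}
By \eqref{diss}, $\varphi^{k,k+1}$ maps the ball of radius $B_k$ into that of radius $B_{k+1}$. Hence $\varphi^{-n,0}(B_{-n})$ decreases in $n$. It is bounded in $C^\alpha$ by \eqref{deriv}, so it converges in $X$. Call the limit $Y^+$, and define $Y^-$ symmetrically.

For $u_j$ as in the statement, \eqref{absorb} gives $\limsup_j\|\varphi^{-t_j,-k}(u_j)\|\leq B_{-k}$ for every $k$. The case $k=1$ gives compactness. By continuity and monotonicity, every limit point is at most $\varphi^{-k,0}(B_{-k})$ for all $k$, and hence at most $Y^+$. The lower bound is symmetric. Since $n\geq B_{-n}$ eventually, the formula for $Y^\pm$ follows.

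Finally, the statement on limit points, applied to $\theta_t\xi$ and to $\xi$ respectively, gives
\[
\varphi^{0,t}(Y^+)=\lim_n\varphi^{-n,t}(n)\leq Y_t^+,
\qquad
Y_t^+=\lim_n\varphi^{0,t}\big(\varphi^{t-n,0}(n)\big)\leq\varphi^{0,t}(Y^+).
\]
The argument for $Y^-$ is the same.
\end{proof}

Thus the pullback attractor of \cite{BGV26} is a single point exactly when $Y^+=Y^-$.

\section{Probabilistic preparations}\label{prob}

\subsection{Cameron--Martin shifts}
Set $\nu=(1+\beta)/2<1$.

\begin{lemma}\label{CM}
\leavevmode
\begin{enumerate}
\item For every $t\neq0$, the map $\theta_t$ is ergodic.
\item For every $h\in C_c^\infty(\R)$, the law of $\xi+h$ is equivalent to $\P$.
\item For every integer $T\geq1$ there is a smooth $h_T\geq0$, supported in $[-T-1,1]$ and equal to $1$ on $[-T,0]$, such that for all $F\in L^2(\P)$,
\[
\limsup_{\eps\downarrow0}\frac1\eps\,\E\big[F(\xi+\eps h_T)-F(\xi)\big]\leq C\|F\|_{L^2}\,T^\nu .
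\]
\end{enumerate}
\end{lemma}

\begin{proof}
Covariances decay in time by the Riemann--Lebesgue lemma. The Gaussian flow $\theta$ is therefore mixing, which gives (1).

A spatially constant $h$ pairs only with the mode $k=0$ of a test function. By Cauchy--Schwarz and (N1), its Cameron--Martin norm satisfies
\[
|h|^2\leq C\int\frac{|\hat h(\zeta)|^2}{S_0(\zeta)}\dd\zeta
\leq C\int|\hat h(\zeta)|^2\big(|\zeta|^{-\beta}+|\zeta|^{\beta'}\big)\dd\zeta<\infty .
\]
By the Cameron--Martin theorem, $\xi+h$ has a positive density $\mathcal E$ with $\E(\mathcal E-1)^2=e^{|h|^2}-1$. This gives (2), and also
\[
\big|\E[F(\xi+\eps h)-F(\xi)]\big|\leq\|F\|_{L^2}\big(e^{\eps^2|h|^2}-1\big)^{1/2}.
\]
Let $h_T$ be the convolution of $\mathbf 1_{[-T-1/2,1/2]}$ with a smooth probability density $\chi_0$ supported in $[-\frac12,\frac12]$. Then $|\hat h_T(\zeta)|\leq C\min\{T,|\zeta|^{-1}\}|\hat\chi_0(\zeta)|$, so $|h_T|^2\leq CT^{1+\beta}$. This proves (3).
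\end{proof}

By (2), an almost sure statement about $\xi$ also holds almost surely for any countable family of shifts of $\xi$. We use this without further comment.

\begin{definition}
A measurable map $Y:\Omega\to X$ is a \emph{stationary point} if almost surely $\varphi^{0,t}(Y_0)=Y_t$ for all $t\geq0$. It is \emph{non-anticipating} if $Y(\xi+h)=Y(\xi)$ almost surely for every $h\in C_c^\infty((0,\infty))$.
\end{definition}

The points $Y^\pm$ are non-anticipating by Lemma~\ref{shift}(1). For any stationary point $Y$, the norms $\|Y_{-n}\|$ are bounded along a subsequence by Poincar\'e recurrence. Lemma~\ref{extremal} then gives $Y^-\leq Y\leq Y^+$, so $\|Y\|$ has moments of all orders. We write
\[
\psi^{s,t}=D\varphi^{s,t}(Y_s),\qquad A(k,n)=\|\psi^{k,n}\|=\|\psi^{k,n}1\| .
\]
By \eqref{deriv} there is a random variable $Q\geq1$ with
\begin{align}\label{Q}
\|\psi^{0,1}\|_{X\to C^\alpha}\leq Q,\qquad\E\log Q<\infty .
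\end{align}
By \eqref{deriv} and Kingman's theorem, the top Lyapunov exponent
\[
\lambda(Y)=\lim_{n\to\infty}\frac1n\log A(0,n)=\inf_{n\geq1}\frac1n\E\log A(0,n)
\]
exists almost surely and is a finite constant. It is the number $\lambda_1$ of \cite{GV26}.

\subsection{From decay in density to exponential stability}

\begin{lemma}\label{midpoint}
Suppose that almost surely both $A(0,n)$ and $A(-n,0)$ tend to zero in density. Then $\lambda(Y)<0$.
\end{lemma}

\begin{proof}
For $N\geq2$, let $E_N$ be the following event: for every $n\geq N$, fewer than half of the indices $j\in\{1,\dots,n-1\}$ satisfy $A(0,j)>\frac12$, and fewer than half satisfy $A(-j,0)>\frac12$. Fix $N$ with $\P(E_N)>0$.

Suppose that $\theta_k\xi,\theta_l\xi\in E_N$ and $l-k\geq N$. By the pigeonhole principle there is $j\in(k,l)$ with $A(k,j)\leq\frac12$ and $A(j,l)\leq\frac12$. Hence $A(k,l)\leq\frac14$.

Let $0\leq k_0<k_1<\cdots$ be the visits of $\theta_k\xi$ to $E_N$. Then $A(0,k_{iN})\leq4^{-i}A(0,k_0)$, and $k_i/i\to1/\P(E_N)$ by Birkhoff's theorem. Therefore $\lambda(Y)\leq-N^{-1}\P(E_N)\log4$.
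\end{proof}

The next lemma is the simplest case of the stable manifold theorem \cite{Rue82,GV26}. We include its short proof.

\begin{lemma}\label{stable}
Let $\lambda(Y)<\lambda'<0$. There is a random variable $\varrho>0$ such that almost surely
\[
\sup_{\|u-Y_0\|\leq\varrho}\|\varphi^{0,t}(u)-Y_t\|=O(e^{\lambda't})\qquad(t\to\infty).
\]
\end{lemma}

\begin{proof}
Choose $\lambda''\in(\lambda(Y),\lambda')$ and $N$ with $\E\log A(0,N)<N\lambda''$. For $r\leq1$ put
\[
\ell^r=\sup_{\|u-Y_0\|\leq r}\|D\varphi^{0,N}(u)\| .
\]
By Lemma~\ref{global}, $\log\ell^1$ is integrable and $\ell^r$ decreases to $A(0,N)$ as $r\downarrow0$. Fix $r$ with $\E\log\ell^r<N\lambda''$. By Birkhoff's theorem, $\Pi_k=\prod_{0\leq j<k}\ell^r_{jN}$ is $O(e^{kN\lambda''})$. Let $\varrho=r/\sup_{k\geq0}\Pi_k$. Induction gives $\|\varphi^{0,kN}(u)-Y_{kN}\|\leq\Pi_k\varrho\leq r$ whenever $\|u-Y_0\|\leq\varrho$. By Lemma~\ref{global} and the definition of $\Omega_0$, passing to times in $[kN,(k+1)N]$ costs a factor $e^{o(k)}$.
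\end{proof}

We will also use an elementary interpolation inequality. If $v\geq0$ and $r\in(0,1]$, averaging over the ball of radius $r$ around a maximum point of $v$ gives
\begin{align}\label{interp}
\|v\|\leq r^\alpha\|v\|_{C^\alpha}+Cr^{-d}\langle v\rangle .
\end{align}

\section{Main results}\label{main}

\subsection{Negativity of the top Lyapunov exponent}

\begin{theorem}\label{negative}
Let $I$ be a trap, and let $Y$ be a non-anticipating stationary point with values in $X_I$. Then $\lambda(Y)<0$.
\end{theorem}

\begin{proof}
Say $\Sigma>0$ on $I$; otherwise reverse the sign of all shifts. Put $\bar A(k,n)=\langle\psi^{k,n}1\rangle$. The parameter $\eps$ runs through $1,\frac12,\frac13,\dots$

\textbf{Step 1. The response to a weak push.}
Fix compact intervals increasing to $I$, and let $J=J(\xi)$ be the first one whose interior contains the range of $Y_0$. Put $m=\min\{1,\frac12m_J\tau_J\}$. This is a strictly positive random variable. Let $h\geq0$ be equal to $1$ on $[0,1]$. Use Lemma~\ref{shift}(3) on $[0,\tau_J]$ and Lemma~\ref{shift}(2) on $[\tau_J,1]$. For small $\eps$ and for $u$ close to $Y_0$, this gives
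\begin{align}\label{onestep}
\varphi^{0,1}_{\xi+\eps h}(u)\geq\varphi_\xi^{0,1}(u+\eps m).
\end{align}

Fix $T$ and write $Y^\eps_k=Y_k(\xi+\eps h_T)$. Since $Y$ is non-anticipating, $Y^\eps_{-T-2}=Y_{-T-2}$. Lemma~\ref{shift}(2) then gives $Y_k^\eps\geq Y_k$ for all $k\geq-T-2$. Define
\[
v^\eps_{-T}=Y_{-T},\qquad v^\eps_{k+1}=\varphi_\xi^{k,k+1}(v_k^\eps+\eps m_k)\qquad(-T\leq k<0).
\]
Then $v_k^\eps\to Y_k$ as $\eps\to0$. For almost every $\xi$ and all small $\eps$, we can therefore apply \eqref{onestep} at each step. Induction gives $Y_0^\eps\geq v_0^\eps$, and the chain rule yields
\[
\liminf_{\eps\to0}\frac1\eps\langle Y_0^\eps-Y_0\rangle\geq\sum_{j=1}^Tm_{-j}\bar A(-j,0).
\]
The quotients on the left are nonnegative. Apply Fatou's lemma, and then Lemma~\ref{CM}(3) with $F=\langle Y\rangle$. By stationarity we obtain
\begin{align}\label{response}
\sum_{j=1}^T\E\big[m_0\bar A(0,j)\big]\leq CT^\nu\qquad\text{for all }T\geq1 .
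\end{align}

\textbf{Step 2. From the mean to the norm.}
By \eqref{Q} and \eqref{interp},
\[
A(0,n)\leq r^\alpha Q_{n-1}A(0,n-1)+Cr^{-d}\bar A(0,n).
\]
Fix $r$ so small that $\E\log(r^\alpha Q)<-1$. By Birkhoff's theorem,
\[
V=\sup_{j\geq0}\,e^j\prod_{i=1}^j\big(r^\alpha Q_{-i}\big)
\]
is finite almost surely. Iterating the previous inequality gives
\[
A(0,n)\leq V_n\Big(e^{-n}+Cr^{-d}\sum_{j=0}^{n-1}e^{-j}\bar A(0,n-j)\Big).
\]
Together with \eqref{response}, this shows that $\sum_{n\leq T}\E[m_0A(0,n)/V_n]\leq CT^\nu$.

\textbf{Step 3. Almost sure decay.}
Since $\nu<1$, summation over dyadic blocks and stationarity give
\[
\sum_{n\geq1}\frac1n\,\E\Big[\frac{m_0A(0,n)}{V_n}\Big]
=\sum_{n\geq1}\frac1n\,\E\Big[\frac{m_{-n}A(-n,0)}{V_0}\Big]<\infty .
\]
Recall that $m_0>0$ and $V_0<\infty$. By Kronecker's lemma, the Ces\`aro means of $A(0,n)/V_n$ and of $m_{-n}A(-n,0)$ tend to zero almost surely. Hence both sequences tend to zero in density.

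The sets $\{n:V_n>q\}$ and $\{n:m_{-n}<1/q\}$ have densities $\P(V>q)$ and $\P(m<1/q)$, which vanish as $q\to\infty$. It follows that $A(0,n)$ and $A(-n,0)$ tend to zero in density. Lemma~\ref{midpoint} completes the proof.
\end{proof}

\subsection{Attraction inside a trap}

\begin{theorem}\label{attract}
In the setting of Theorem~\ref{negative}, almost surely, for every compact interval $J\subset I$,
\[
\limsup_{t\to\infty}\frac1t\log\sup_{u\in X_J}\|\varphi^{0,t}(u)-Y_t\|\leq\lambda(Y)<0 .
\]
In particular, $Y$ is the only stationary point with values in $X_I$, whether non-anticipating or not.
\end{theorem}

\begin{proof}
\textbf{Step 1. A push is forgotten.}
Let $h\in\mathcal H$ and $w_n=Y_n(\xi+h)-Y_n(\xi)$. We have $w_0=0$, since $Y$ is non-anticipating. By Lemma~\ref{shift}(2), the functions $w_n$, $n\geq0$, are all nonnegative or all nonpositive. By Lemma~\ref{CM}(2), Birkhoff's theorem holds almost surely at both $\xi$ and $\xi+h$, with the same limit. Hence
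\[
\frac1T\sum_{n=1}^T\langle|w_n|\rangle=\Big|\frac1T\sum_{n=1}^T\langle w_n\rangle\Big|\longrightarrow|\E\langle Y\rangle-\E\langle Y\rangle|=0 .
\]
For the same reason, $\|w_n\|_{C^\alpha}\leq2q$ outside a set of upper density at most $2\P(\|Y\|_{C^\alpha}>q)$. This probability vanishes as $q\to\infty$, by \eqref{deriv}. By \eqref{interp}, $\|w_n\|$ tends to zero in density. Almost surely, this holds for all $h\in\mathcal H$ at once.

\textbf{Step 2. Sandwiching.}
Enlarge $J$ so that $Y_0\in X_J$, and take $h^\pm$ from Corollary~\ref{overtake}. The shifts vanish near $[1,\infty)$, so
\[
Y_n(\xi+h^-)\leq\varphi_\xi^{0,n}(u)\leq Y_n(\xi+h^+)\qquad(u\in X_J,\ n\geq1).
\]
By Step 1, $\Delta_n=\sup_{u\in X_J}\|\varphi^{0,n}(u)-Y_n\|$ tends to zero in density.

Let $\lambda'\in(\lambda(Y),0)$, and let $\varrho$ be given by Lemma~\ref{stable}. For small $\eta>0$, the set $\{n:\varrho_n>\eta\}$ has positive density. Thus $\Delta_n\leq\varrho_n$ for some $n$, and Lemma~\ref{stable} applies from time $n$ on. Letting $\lambda'\downarrow\lambda(Y)$ along a sequence proves the estimate.

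If $Y'$ is another stationary point with values in $X_I$, the stationary sequence $\|Y_n'-Y_n\|$ tends to zero almost surely. It therefore vanishes.
\end{proof}

\subsection{Classification}
Recall $\ua$ and $\oa$ from \eqref{barriers}. By dissipativity, $\ua<\infty$ and $\oa>-\infty$. We first locate $Y^\pm$ relative to the zeros of $\Sigma$.

\begin{proposition}\label{locate}
Almost surely $Y^+\geq\ua$ and $Y^-\leq\oa$. If $a>\ua$ is a zero of $\Sigma$, then $Y^+<a$ almost surely. If $a<\oa$ is a zero of $\Sigma$, then $Y^->a$ almost surely.
\end{proposition}

\begin{proof}
By the symmetry $u\mapsto-u$ it suffices to treat $Y^+$. If $\ua$ is finite, then $\Sigma(\ua)=0\leq f(\ua)$. Lemma~\ref{positive}(2) gives $\varphi^{-n,0}(n)\geq\ua$ for large $n$, so $Y^+\geq\ua$.

Put $y=\max Y^+$. At a zero $a>\ua$ of $\Sigma$ we have $f(a)<0$, so $y_0\leq a$ implies $y_1<a$. (In this proof, $y_k=y\circ\theta_k$.) By ergodicity, either $y<a$ almost surely or $y>a$ almost surely.

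Suppose that the second alternative occurs for some zero $a>\ua$, and let $a^*$ be the supremum of these zeros. Then $a^*$ is finite, it is a zero larger than $\ua$, and $y\geq a^*$ almost surely. The dichotomy gives $y>a^*$ almost surely.

Let $a'$ be the infimum of the zeros larger than $a^*$. Each of them exceeds $y$ almost surely, so $a^*<y\leq a'$. If $a'$ is finite, it is itself such a zero. In either case $y<a'$, and $\Sigma$ has no zero in $(a^*,y]$.

Since $\varphi^{0,1}(a^*)<a^*$, there is $c\in(a^*,y]$ with $\varphi_\xi^{0,1}(c)<a^*$. Corollary~\ref{overtake}, applied with $J=[c,y]$, yields $h\in\mathcal H$ such that
\[
Y_1^+(\xi+h)=\varphi^{0,1}_{\xi+h}\big(Y_0^+(\xi)\big)\leq\varphi_{\xi+h}^{0,1}(y)\leq\varphi_\xi^{0,1}(c)<a^* .
\]
But almost surely $\max Y_1^+(\xi+h)>a^*$ for all $h\in\mathcal H$, by Lemma~\ref{CM}(2). This is a contradiction.
\end{proof}

\begin{definition}
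Equation \eqref{MAIN} \emph{synchronizes exponentially} if $Y^+=Y^-=:Y$ almost surely, $\lambda(Y)<0$, and almost surely, for every $R>0$,
\begin{align}
\limsup_{t\to\infty}\frac1t\log\sup_{\|u\|\leq R}\|\varphi^{0,t}(u)-Y_t\|&\leq\lambda(Y),\label{forward}\\
\limsup_{t\to\infty}\frac1t\log\sup_{\|u\|\leq R}\|\varphi^{-t,0}(u)-Y_0\|&\leq\lambda(Y).\label{pullback}
\end{align}
\end{definition}

In this case $Y$ is the only stationary point.

\begin{theorem}\label{classification}
Under Assumptions~\ref{coef} and~\ref{noise}, the following statements hold.
\begin{enumerate}
\item If $\ua<\oa$, in particular if $\Sigma$ has no zero, then \eqref{MAIN} synchronizes exponentially.
\item If $\ua>\oa$, then $Y^-\leq\oa<\ua\leq Y^+$ almost surely.
\item If $\ua=\oa=a$, then the constant $a$ is a stationary point.
\begin{enumerate}
\item If $\lambda(a)<0$, then \eqref{MAIN} synchronizes exponentially, with $Y=a$.
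\item If $\lambda(a)>0$, then $Y^-<a<Y^+$ and $\lambda(Y^\pm)<0$. Almost surely, for every $u\neq a$ with $\pm(u-a)\geq0$,
\[
\limsup_{t\to\infty}\frac1t\log\|\varphi^{0,t}(u)-Y_t^\pm\|\leq\lambda(Y^\pm).
\]
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{proof}
Statement (2) is contained in Proposition~\ref{locate}.

\textbf{Step 1. Rates.}
We show that $Y^+=Y^-=Y$ and $\lambda(Y)<0$ imply \eqref{forward} and \eqref{pullback}. Let $\lambda'\in(\lambda(Y),0)$, and take $\varrho$ from Lemma~\ref{stable}. By Lemma~\ref{extremal} and stationarity,
\[
\Delta_n=\sup_{\|u\|\leq R}\|\varphi^{0,n}(u)-Y_n\|
\]
tends to zero in probability. Hence $\P(\Delta_n\leq\varrho_n)\to1$, and almost surely $\Delta_n\leq\varrho_n$ for some $n$. This gives \eqref{forward}.

By \eqref{forward}, there are constants $R',C'$ such that the event
\[
E=\Big\{B\leq R'-1,\quad\sup_{\|u\|\leq R'}\|\varphi^{0,t}(u)-Y_t\|\leq C'e^{\lambda't}\ \text{ for all }t\geq0\Big\}
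\]
has positive probability. Let $\eps>0$. By Birkhoff's theorem, for all large $t$ there is an integer $k\in[(1-2\eps)t,(1-\eps)t]$ with $\theta_{-k}\xi\in E$. For large $t$ and $\|u\|\leq R$, estimate \eqref{absorb} gives $\|\varphi^{-t,-k}(u)\|\leq R'$. Thus $\|\varphi^{-t,0}(u)-Y_0\|\leq C'e^{\lambda'(1-2\eps)t}$, which proves \eqref{pullback}.

\textbf{Step 2. Proof of (1).}
Every zero of $\Sigma$ is at most $\ua$ or at least $\oa$, so $I=(\ua,\oa)$ is a trap. By Proposition~\ref{locate}, $\ua<Y^-\leq Y^+<\oa$. Theorems~\ref{negative} and~\ref{attract} give $\lambda(Y^+)<0$ and $Y^-=Y^+$. Now apply Step 1.

\textbf{Step 3. A dichotomy in case (3).}
Here $\Sigma(a)=f(a)=0$, so $a$ is stationary. By symmetry we consider only $Y^+$. The event $\{Y^+=a\}$ is forward invariant, so it has probability zero or one.

Suppose that it has probability zero. Since $Y^+\geq a$, Lemma~\ref{positive}(1) gives $Y^+>a$. Let $a'$ be the infimum of the zeros of $\Sigma$ larger than $a$. As in the proof of Proposition~\ref{locate}, we get $a'>a$ and $Y^+<a'$. Thus $I=(a,a')$ is a trap that contains the values of $Y^+$, and Theorems~\ref{negative} and~\ref{attract} apply.

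Let $a\leq u\leq R$ and $u\neq a$. Then $\varphi^{0,n}(u)>a$ for $n\geq1$. Moreover, by Lemma~\ref{extremal},
\[
\P\big(\varphi^{0,n}(R)<a'\big)=\P\big(\varphi^{-n,0}(R)<a'\big)\longrightarrow1 .
\]
So almost surely all such solutions enter $X_I$, and then they converge to $Y^+_t$ at the rate $\lambda(Y^+)$.

If $\lambda(a)<0$, this is impossible. Indeed, by Lemma~\ref{stable}, solutions starting slightly above $a$ converge to $a$. This would force $\|Y_t^+-a\|\to0$, and hence $Y^+=a$. Therefore $Y^\pm=a$, and Step 1 gives (3a).

\textbf{Step 4. Proof of (3b).}
It remains to show that $\lambda(a)>0$ implies $Y^+\neq a$. From now on $\psi$, $A$ and $Q$ refer to the stationary point $a$. The quantity $\underline A(k,n)=\min\psi^{k,n}1$ is supermultiplicative, and its logarithm is integrable by \eqref{deriv}. We claim that its almost sure growth rate is also $\lambda(a)$.

For $q\geq1$, the set $\mathcal K_q=\{v\geq0:\|v\|=1,\ \|v\|_{C^\alpha}\leq q\}$ is compact in $X$. By Lemma~\ref{positive}(1), we can choose first $q$ and then $\eta>0$ so that the event
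\[
E=\{Q_{-1}\leq q,\ \ \psi^{0,1}v\geq\eta\text{ for all }v\in\mathcal K_q\}
\]
satisfies $\E[\mathbf 1_{E^c}\log Q_{-1}]<\lambda(a)$. Almost surely there are infinitely many $n$ with $\theta_n\xi\in E$ and $A(0,n)\geq A(0,n-1)$. Otherwise we would have
\[
\log A(0,T)\leq O(1)+\sum_{n\leq T}\mathbf 1_{E^c}(\theta_n\xi)\log Q_{n-1},
\]
which contradicts Birkhoff's theorem. For such $n$, estimate \eqref{Q} gives $\psi^{0,n}1/A(0,n)\in\mathcal K_q$. Hence $\underline A(0,n+1)\geq\eta A(0,n)$, and the claim follows.

By Kingman's theorem there is $N$ with $\E\log\underline A(0,N)>0$. Put
\[
g^r=\min_{0\leq c\leq r}\ \min_{\T^d}D\varphi^{0,N}(a+c)1 .
\]
By Lemma~\ref{global}, $\log g^1$ is integrable and $g^r$ increases to $\underline A(0,N)$ as $r\downarrow0$. Fix $r\leq1$ with $\E\log g^r>0$. For $c\geq0$ we have $\varphi^{0,N}(a+c)\geq a+g^r\min\{c,r\}$. Iterating gives
\[
\varphi^{-kN,0}(a+r)\geq a+r\inf_{j\geq1}\prod_{i=1}^jg^r_{-iN}\qquad(k\geq1).
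\]
The products tend to infinity almost surely, so the infimum is positive. Lemma~\ref{extremal} now gives $Y^+>a$.
\end{proof}

We specialise the theorem to the equation of \cite{GV26,BGV26}.

\begin{corollary}\label{linear}
Let $f(u)=\mu u$ with $\mu<0$.
\begin{enumerate}
\item If $\Sigma(0)\neq0$, then \eqref{MAIN} synchronizes exponentially for every $\mu<0$.
\item If $\Sigma(0)=0$, there is $\mu_c\in\R$, independent of $\mu$, such that $\lambda(0)=\mu-\mu_c$. For $\mu<\mu_c$ the equation synchronizes exponentially. For $\mu_c<\mu<0$ it has two exponentially stable stationary points $Y^-<0<Y^+$.
\end{enumerate}
\end{corollary}

\begin{proof}
In the first case $\ua<0<\oa$, and in the second $\ua=\oa=0$. In the second case, linearizing \eqref{classical} shows that $e^{-\mu t}D\varphi_n^{0,t}(0)$ does not depend on $\mu$. This passes to the limit by Lemma~\ref{global}. Now apply Theorem~\ref{classification}.
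\end{proof}

\begin{remark}
Both regimes in (2) occur. For $\kappa<1/3$, lowering the renormalisation constants $C_n$ by a fixed $c$ preserves (N2) and lowers $\mu_c$ by $c\,\Sigma'(0)^2$. The result \cite[Theorem~3.12]{BGV26} for It\^o equations corresponds to $\mu_c\geq0$.
\end{remark}

\subsection{The Chafee--Infante equation}\label{secCI}
The argument of Theorem~\ref{negative} is not tied to periodic boundary conditions. We illustrate this in the setting of \cite{BEN23}, where it becomes very short. Consider
\begin{align}\label{chafee}
\mathrm du=(\partial_x^2u+\mu u-u^3)\dd t+\sqrt{\mathcal Q}\dd W
\end{align}
on a bounded interval with Dirichlet boundary conditions. Here $\mu\in\R$, $W$ is a cylindrical Wiener process, and $\mathcal Q=(-\partial_x^2)^{-2b}$ with $b\in(0,\frac14)$.

By \cite[Section~2]{BEN23}, this equation generates a $C^1$ cocycle on $L^2$ whose attractor is a single point $Y$. This point is measurable with respect to the past, and $Y_t(x)$ is continuous in $(t,x)$. The usual energy estimate gives $\E\|Y\|_{L^2}^2<\infty$. The linearization $\psi^{s,t}$ is the propagator of $\partial_tv=\partial_x^2v+(\mu-3Y_t^2)v$. Below, operator norms and the scalar product $(\cdot,\cdot)$ are those of $L^2$.

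\begin{theorem}\label{CI}
For every $\mu\in\R$, the top Lyapunov exponent $\lambda=\lim_{t\to\infty}t^{-1}\log\|\psi^{0,t}\|$ of \eqref{chafee} is strictly negative.
\end{theorem}

\begin{proof}
Let $e_1\geq0$ be the first normalised Dirichlet eigenfunction, so that $\mathcal Qe_1=q_1e_1$ with $q_1>0$. Since $|\sin kx|\leq k|\sin x|$, the Dirichlet heat kernel at time one is at most $Ce_1(x)e_1(y)$. The potential $\mu-3Y^2$ is at most $\mu$. Hence $0\leq\psi^{s,s+1}v\leq C(v,e_1)e_1$ for $v\geq0$, with a deterministic constant. Using this at both ends of the time interval gives
\begin{align}\label{harnack}
\|\psi^{-1,s+1}\|\leq C\,(\psi^{0,s}e_1,e_1)\qquad(s\geq0).
\end{align}

Add the forcing $\eps e_1$ to \eqref{chafee} during $[-T,0]$. This is a Cameron--Martin shift of norm $\eps\sqrt{T/q_1}$, and it does not change $Y_{-T}$. The resulting change $w$ of the stationary solution solves
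\[
\partial_tw=\partial_x^2w+\mu w-\big((Y+w)^3-Y^3\big)+\eps e_1,\qquad w(-T)=0 .
\]
Thus $w\geq0$, and $w(0)/\eps\to\int_{-T}^0\psi^{s,0}e_1\dd s$ as $\eps\downarrow0$. Fatou's lemma and the Cameron--Martin bound from the proof of Lemma~\ref{CM} give
\[
\int_0^T\E(\psi^{0,s}e_1,e_1)\dd s\leq\sqrt{T/q_1}\ \big(\E(Y,e_1)^2\big)^{1/2}.
\]

Suppose that $\lambda\geq0$. By subadditivity, $\E\log\|\psi^{0,t}\|\geq\lambda t\geq0$, so $\E\|\psi^{0,t}\|\geq1$ for all $t$ by Jensen's inequality. Together with \eqref{harnack}, this gives $T\leq C\sqrt T$ for all $T$, which is false.
\end{proof}

\appendix
\section{Proof of Proposition~\ref{local}}\label{app}

This is the fixed point argument of \cite[Theorem~7.8]{Hai14}, with the dependence on $K$ and $R$ made explicit. Similar bookkeeping appears in \cite[Section~2]{GV26} and \cite{ES26}.

Fix $\gamma\in(1+\kappa,2)$. Let $\mathcal D$ be the space $\mathcal D^{\gamma,0}$ of function-like modelled distributions on $(s,t]\times\T^d$, with weights at the initial time. The solution is the reconstruction of the fixed point of
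\[
U=\mathcal N(U)+Gu,\qquad\mathcal N(U)=\mathcal P\big(\Sigma(U)\Xi+f(U)\big).
\]
Here $\mathcal P$ is the lifted heat convolution starting at time $s$, and $Gu$ is the lift of $P_{\cdot-s}u$. We use the following facts. Their constants are uniform over models in a fixed bounded set.

\begin{itemize}
\item The product is bounded on $\mathcal D$. Multiplication by $\Xi$ is bounded from $\mathcal D$ to $\mathcal D'=\mathcal D^{\gamma-1-\kappa,-1-\kappa}$ \cite[Proposition~6.12]{Hai14}. Truncation also maps $\mathcal D$ boundedly into $\mathcal D'$.
\item On each ball of $\mathcal D$, the map $U\mapsto F(U)$ is bounded and Lipschitz, with constants at most $C\|F\|_{C^k}$. The norm is taken over a bounded interval that depends on the ball, and $k$ depends only on $\kappa$ and $\gamma$. See \cite[Proposition~6.13]{Hai14} and \cite[Lemma~A.1]{ES26}.
\item Since $-1-\kappa>-2$, there is $\vartheta>0$ with $\|\mathcal PV\|_{\mathcal D}\leq C(t-s)^\vartheta\|V\|_{\mathcal D'}$ \cite[Theorem~7.1 and Lemma~7.3]{Hai14}. Heat kernel bounds give $\|Gu\|_{\mathcal D}\leq C\|u\|$.
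\item Let $\alpha=1-\kappa$. By the definition of the weighted norm, the reconstruction of $U$ at time $t$ has supremum norm at most $\|U\|_{\mathcal D}$ and $C^\alpha$ norm at most $C(t-s)^{-1/2}\|U\|_{\mathcal D}$.
\end{itemize}

\textbf{Step 1. Normalisation.}
Rescale the model by multiplying each symbol with $j$ noises by $K^{-j}$. The re-expansion maps never increase the number of noises, and their entries that preserve it are fixed polynomials in the increments. The new model therefore has norm bounded by a universal constant.

If we also replace $u$ by $u/R$, we obtain the same equation with coefficients $K\Sigma(R\,\cdot)/R$ and $f(R\,\cdot)/R$. It suffices to consider initial data with $\|u\|<2$. On any fixed bounded interval, the $C^{k+3}$ norms of the new coefficients are at most $\Lambda=\poly(K,R)$.

\textbf{Step 2. The fixed point.}
The identity $F(U+V)-F(U)=\int_0^1F'(U+rV)V\dd r$ and the first two facts show that $\mathcal N$ is $C^2$. Fix a ball of $\mathcal D$ that contains the unit neighbourhood of $\{Gu:\|u\|<2\}$. On this ball, $\mathcal N$ and its first two derivatives are bounded by $\eta=C\Lambda(t-s)^\vartheta$.

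If $\eta\leq\frac12$, the contraction principle and the implicit function theorem give a $C^2$ solution $u\mapsto U(u)$. It satisfies
\[
\|U(u)-Gu\|_{\mathcal D}+\|DU(u)-G\|_{X\to\mathcal D}\leq C\eta,\qquad\|D^2U(u)\|\leq C .
\]
Reconstructing at time $t$ and undoing the scaling gives \eqref{short} and \eqref{smooth}, for suitable $C$ and $p$.

Joint continuity of $\varphi^{s,t}(u)$ in the model and in $u$ is part of \cite[Theorem~7.8]{Hai14}. The uniform bound on $D^2U$ shows that $D\varphi^{s,t}(u)v$ is a locally uniform limit of difference quotients. It is therefore jointly continuous as well. \qed

\end{document}
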